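\documentclass[reqno,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ten}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}

\begin{document}

\title{The commuting quantum chromatic number of a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every fixed $p\in(0,1)$, the commuting quantum chromatic number and the tracial rank of the random graph $G(n,p)$ are $n^{1/2+o(1)}$ with high probability. The Lov\'asz bound thus has the correct exponent for almost all graphs, whereas the classical chromatic number has order $n/\log n$. In particular, the commuting operator version of a conjecture of Cameron, Montanaro, Newman, Severini and Winter is false. The proof constructs a tracial state as a convergent sum over planar diagrams. Positivity in all degrees is deduced from a factorisation along minimum cuts and an index count for plane graphs with identified edges.
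\end{abstract}

\maketitle

\section{Introduction}

In the graph colouring game, two separated players each receive a vertex of a graph $G$ and answer with one of $c$ colours. They must give equal colours to equal vertices and different colours to adjacent ones. Classical players can always win precisely when $c\geq\chi(G)$. Entangled players may need fewer colours, and the game has become a standard test of the power of entanglement and of the differences between its mathematical models \cite{ahks,cmnsw,psstw,pt}.

In the commuting operator model, a perfect strategy amounts to a tracial von Neumann algebra containing projection-valued measures (PVMs) $\{E_{v,a}\}_{a=1}^c$, one for each vertex $v$, such that
$$E_{u,a}E_{v,a}=0, \ \ \ u\sim v, \ a=1,\dots,c;$$
see \cite{psstw}. The least such $c$ is the \textit{commuting quantum chromatic number} $\chi_{qc}(G)$. Restricting to finite-dimensional algebras gives the quantum chromatic number $\chi_q(G)$. With $\vartheta$ denoting the Lov\'asz number, one has
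$$\vartheta(\overline G)\leq\chi_{qc}(G)\leq\chi_q(G)\leq\chi(G).$$

Large quantum advantages are known for specially constructed graphs (see \cite{ahks}, and \cite{cm} for recent work). Cameron, Montanaro, Newman, Severini and Winter \cite{cmnsw} asked what happens for the random graph $G(n,p)$, and conjectured that $\chi_q=\chi$ almost surely. For fixed $p$, the two ends of the above chain have orders $\sqrt n$ \cite{juh} (see also \cite{px}) and $n/\log n$ \cite{boll}. We know of no published bound on $\chi_q(G(n,p))$ or $\chi_{qc}(G(n,p))$ which improves on these orders. The closest results concern the commutative sum-of-squares hierarchy. Barak, Hopkins, Kelner, Kothari, Moitra and Potechin \cite{bhkkmp} showed that in degree $o(\log n)$ it cannot exclude independent sets of size $n^{1/2-\eta}$ in $G(n,1/2)$, and Kothari and Manohar \cite{km} proved an analogue for colouring. The functionals in these works are positive only in low degree, and necessarily so, since a positive functional would produce a classical solution.

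In this paper we determine the exponent in the commuting operator model. For fixed $p\in(0,1)$ and $\eta>0$, we prove that $G=G(n,p)$ satisfies
$$c_p\sqrt n\leq\chi_{qc}(G)\leq n^{1/2+\eta}$$
with high probability, where $c_p>0$ depends only on $p$. See Theorem \ref{t:main}. Our algebras are not shown to be finite-dimensional, so the conjecture for $\chi_q$ itself remains open.

The main step, taken in section 4, is the construction of projections of trace $n^{-1/2-\eta}$ which are orthogonal along the edges of $G$ (Theorem \ref{t:rank}). Their moments are a planar variant of the pseudo-calibrated moments of \cite{bhkkmp}, and the idea of factorising a moment matrix along leftmost and rightmost minimum cuts also comes from that paper. Planar graphs are known to govern quantum isomorphism \cite{mr} and perturbative free Gibbs laws \cite{gm}. Since we need moments of every degree, our diagrams are arbitrarily large, and their vertices cannot receive distinct labels. Repeated labels cause the random factors on different edges to cancel. Section 3 contains the combinatorial estimates which control this effect with no loss in the exponent.

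In section 5 we turn the projections into an exact colouring. We close with some questions that remain open.

\section{Preliminaries}

Here we collect the material we need on colourings, random matrices and planar diagrams. Throughout, $p\in(0,1)$ is fixed and $G$ is a graph on $[n]=\{1,\dots,n\}$. We put
$$H(u,v)=\begin{cases}-1&u\sim v,\\ 0&u=v,\\ p/(1-p)&\text{otherwise.}\end{cases}$$
For $G=G(n,p)$, the entries above the diagonal are independent and centred, and $\|H\|=O(\sqrt n)$ with high probability \cite{fk}.

\subsection{Tracial Rank}
A \textit{packing} of $G$ is a family of projections $\{P_v\}_{v\in[n]}$ in a tracial von Neumann algebra $(\mc M,\tau)$ such that $P_uP_v=0$ whenever $u\sim v$. The \textit{tracial rank} $\xi_{tr}(G)$ \cite{psstw} is the infimum of those $k$ for which some packing has $\tau(P_v)\geq1/k$ for all $v$. The following spectral bound is standard.

\begin{lemma}\label{l:lower} Both $\xi_{tr}(G)$ and $\chi_{qc}(G)$ are at least $n/(1+\|H'\|)$, where $H'=\frac{1-p}{p}H$.
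\end{lemma}

\begin{proof} Given a packing, put $T=\sum_vP_v$. The matrix $[\tau(P_uP_v)]$ is positive, so
$$\tau(T)^2\leq\tau(T^2)=\sum_{u,v}(\delta_{u,v}+H'(u,v))\tau(P_uP_v)\leq(1+\|H'\|)\tau(T).$$
This gives the first bound. For the second, each colour defines a packing, and the corresponding numbers $\tau(T)$ add up to $n$.
\end{proof}

\subsection{Graph Matrices}\label{s:gm}
Let $\Gamma$ be a simple graph with two sets of vertices $I$ and $O$, its \textit{inputs} and \textit{outputs}, which may overlap. A \textit{cut} is a set of vertices meeting every path from $I$ to $O$, including one-vertex paths. Let $s$ be the minimum size of a cut, let $i$ be the number of isolated vertices outside $I\cup O$, and put
$$\nu(\Gamma)=|V(\Gamma)|-s+i.$$
The \textit{graph matrix} of $\Gamma$ is
$$M_\Gamma(\alpha,\beta)=\sum_\vphi\prod_{xy\in E(\Gamma)}H(\vphi(x),\vphi(y)), \ \ \ \alpha\in[n]^I, \ \beta\in[n]^O,$$
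where $\vphi$ runs over the injective maps $V(\Gamma)\rightarrow[n]$ extending $\alpha$ and $\beta$.

\begin{theorem}[\cite{amp}; see also {\cite[Theorem 4.8]{blnv}}]\label{t:gm} For fixed $(\Gamma,I,O)$ and $G=G(n,p)$, we have $\mathbb E\|M_\Gamma\|\leq n^{\nu(\Gamma)/2}(\log n)^{O(1)}$.
\end{theorem}

The cited statement is for uniform random signs. It implies the version above by Jensen's inequality, as $M_\Gamma$ is multilinear and $H(u,v)=C\,\mathbb E[\zeta_{uv}\mid G]$, $u<v$, for a constant $C$ and independent uniform signs $\zeta_{uv}$ coupled to $G$ edge by edge.

We will combine graph matrices as follows. Let $T_1,\dots,T_q$ be functions of variables ranging over $[n]$. Declare some variables to be row indices, some to be column indices, and some to be frozen at given values. Summing $T_1\cdots T_q$ over the other variables gives a matrix $T$. Call a variable of $T_j$ an input if it is frozen, is a row index, or occurs in an earlier factor. Call it an output if it is frozen, is a column index, or occurs in a later factor. Summing over its remaining variables turns $T_j$ into a matrix, and
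\begin{equation}\label{e:circuit}\|T\|\leq\|T_1\|\cdots\|T_q\|.\end{equation}
Indeed, $T$ is a product of blocks of these matrices, each tensored with an identity.

\subsection{Diagrams}
A \textit{diagram} $D$ is a finite multigraph drawn in a square, up to isotopy. Its \textit{links} are of two kinds, \textit{edges} and \textit{chords}. It also has \textit{legs}, which join vertices to the left or right side of the square and are numbered from the top. There are no crossings, no loops, and no faces bounded by just two links. Every vertex must be joined through links to a vertex with a leg. By Euler's formula, a diagram with $h$ vertices and $l$ legs has $O(h+l)$ links, so there are at most $C^{h+l}$ such diagrams \cite{tutte}.

Unless links are mentioned, \textit{paths, cuts, neighbours and connectedness refer to edges only}. We write $V$ for the vertex set, $I$ and $O$ for the sets of vertices with left and right legs, and $D^*$ for the mirror image of $D$. A vertex of $I\cap O$ is \textit{shared}. We call $D$ \textit{plain} if no vertex has two legs on the same side.

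For $A\subseteq V$, let $N(A)$ be the set of neighbours of $A$ outside $A$, and put
$$\partial A=(I\cup N(A))\setminus A, \ \ \ \partial^*A=(O\cup N(A))\setminus A.$$
We call $A$ \textit{tight} if $|\partial Z|>|\partial A|$ for every proper subset $Z$ of $A$. For $Z\subseteq Y\subseteq V$, let $\Gamma(Z,Y)$ be the subgraph on $(Y\setminus Z)\cup\partial Y$, without the links that have both ends in $\partial Y$.

A pair $(I',O')$ of vertex sets in a graph is \textit{strict} if no edge has both ends in $O'$, every vertex outside $O'$ is joined to $I'$ by a path avoiding $O'$, and $O'$ is the only cut between $I'$ and $O'$ of size at most $|O'|$.

\begin{lemma}\label{l:tight} Every $Y\subseteq V$ has a smallest subset $Y^\circ$ minimising $|\partial(\cdot)|$. This subset is tight and contains every tight subset of $Y$. Moreover,
\begin{enumerate}
\item $\Gamma(Y^\circ,Y)$ contains $|\partial Y^\circ|$ disjoint paths from $\partial Y^\circ$ to $\partial Y$;
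\item if $Y$ is tight and $Z\subseteq Y$, then $(\partial Z,\partial Y)$ is strict in $\Gamma(Z,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof} The function $|\partial A|=|A\cup N(A)\cup I|-|A|$ is submodular, so its minimisers are closed under intersection. This gives $Y^\circ$, which is clearly tight. If $A\subseteq Y$ were tight and not contained in $Y^\circ$, we would have
$$|\partial(A\cup Y^\circ)|\leq|\partial Y^\circ|+|\partial A|-|\partial(A\cap Y^\circ)|<|\partial Y^\circ|.$$
Next, let $S$ be a cut between $\partial Z$ and $\partial Y$ in $\Gamma(Z,Y)$. Add to $Z$ all vertices joined to $\partial Z$ by a path avoiding $S$. The resulting set $Z'\subseteq Y$ has $\partial Z'\subseteq S$. For $Z=Y^\circ$ this gives (1), by Menger's theorem. If $Y$ is tight and $|S|\leq|\partial Y|$, it gives $Z'=Y$ and $S=\partial Y$, which is (2).
\end{proof}

\section{Identifications in Plane Graphs}

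Consider a plane multigraph whose links are edges and chords, possibly with legs. A \textit{grouping} is a partition of its edges into \textit{groups}, together with an orientation of each edge. It generates an equivalence relation on the vertices: we identify the heads of the edges in a group, the tails of the edges in a group, and the two ends of each chord. The equivalence classes will simply be called \textit{classes}. We always require that the ends of an edge lie in different classes.

A \textit{corner} is the angle between two cyclically consecutive half-edges at a vertex, where legs and ends of chords also count as half-edges. Each half-edge has two sides, called \textit{flags}, and each flag \textit{faces} the half-edge across its corner. Given a set $F$ of edges, a flag of $F$ is \textit{exposed} if it does not face an edge of $F$. We write $t(F)$ for the number of exposed flags. Note that there is an even number of them at each vertex.

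\begin{lemma}\label{l:closed} Suppose a plane multigraph without legs has $h$ vertices and a grouping with $c$ classes. Chords may be loops. Let $b$ be the number of isolated vertices plus the number of chords which face themselves. Then there are disjoint non-empty unions of groups $F_1,F_2,\dots$ such that
$$2c\leq h+b+\sum_i\Big(2-\frac{t(F_i)}{4}\Big).$$
\end{lemma}

The proof counts sign changes, in the manner of Cauchy's rigidity argument and the discrete index formula (see, e.g., \cite{ggt}).

\begin{proof} We begin with three reductions. First, replace each chord by two edges directed towards a new vertex, forming a new group. This raises $2c-h$ by one per chord. Suppose a union of groups $F'$ contains $g$ new groups, and let $F$ be its set of old edges. Then $t(F')\geq t(F)-4g$. If $F$ is empty, then $2-t(F')/4\leq g$, unless $F'$ comes from a single chord facing itself, in which case the excess is at most one. We may therefore assume that there are no chords, and clearly also that there are no isolated vertices.

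Second, suppose that splitting a vertex in two, along two of its corners, increases the number of classes. The split raises $2c-h$ by one. It affects only four flags, so it lowers $\sum_it(F_i)$ by at most four. The inequality for the split graph thus implies the original one, and we may assume that no such split exists. This has the following consequence.
\begin{enumerate}
\item[($*$)] Give signs to the half-edges at the vertices of a class, so that corresponding ends of edges in a group have the same sign. If both signs occur, then the sign changes at four or more corners.
\end{enumerate}
Indeed, with no changes the class would fall into two classes, and two changes would give a split.

Third, we may assume that the quotient graph, whose vertices are the classes, is connected. It has no loops. Let $e$ be the number of edges of the plane graph, and $f$ the total number of facial walks of its components. There are $2e$ corners, and $2e-2f\leq2h-4$ by Euler's formula. We will orient the quotient graph and lift this new orientation. Call a corner \textit{mixed} if one of its half-edges is incoming and the other outgoing. By ($*$), a class which is neither a source nor a sink has at least four mixed corners.

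A block of a graph has an acyclic orientation with any two prescribed vertices as its only source and sink \cite{lec}. If the quotient is a single block, such an orientation gives at least $4(c-2)$ mixed corners, and at least two unmixed corners on each facial walk. Hence $2c\leq h+2$, and we take $F_1$ to be the set of all edges.

Otherwise, root the block tree at a cut vertex of the quotient. Each block $\beta$ then has a parent class. Choose another class of $\beta$ as its \textit{tip}, taking a cut vertex if $\beta$ is not a leaf. Orient $\beta$ acyclically, with its parent as only source and its tip as only sink. Now toss an independent fair coin for each cut vertex, and on heads reverse all blocks of which it is the parent. Suppose there are $\ell$ leaf blocks and $\ell'$ other blocks. Only the root and the tips can be sources or sinks, and the tip of a non-leaf block is one with probability $1/2$. The expected number of mixed corners is thus at least
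$$4(c-1-\ell-\ell'/2).$$

Let $F_\beta$ be the set of edges over $\beta$, and let $t_\beta$ count its exposed flags at the parent class of $\beta$. By ($*$), $t_\beta\geq4$. A corner between two blocks with the same parent is always unmixed, and contributes two to $\sum_\beta t_\beta$. Any other corner between different blocks is unmixed with probability $1/2$, and contributes one.

In addition, every facial walk has two unmixed corners whose two edges lie over a common block. This is clear if the walk stays over one block. If not, the blocks it visits form a subtree with at least two leaves. In each of these leaves it makes a closed excursion, which must change direction by acyclicity. Taking expectations, we obtain
$$4(c-1-\ell-\ell'/2)+2f+\frac12\sum_\beta t_\beta\leq2e,$$
and therefore
$$2c\leq h+\sum_{\beta\text{ a leaf}}\Big(2-\frac{t_\beta}4\Big)+\sum_{\beta\text{ not a leaf}}\Big(1-\frac{t_\beta}4\Big).$$
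The last sum is non-positive, and $t_\beta=t(F_\beta)$ for a leaf.
\end{proof}

\begin{example}\label{ex:fold} In $K_{2,m}$, $m\geq 2$, let the two edges at each of the $m$ middle vertices form a group, directed towards that vertex. Then $h=m+2$, $c=m+1$, and each group has $t=4$. Thus every group consisting of the two edges of a corner can add one to $2c-h$. The chords in section 4 serve to cancel such groups.
\end{example}

We next derive a version of Lemma \ref{l:closed} suited to operator norms. Let $D$ be a diagram with a grouping. Suppose that some groups, including all singleton groups, are marked either $\mathsf L$ or $\mathsf R$. A class receives the mark $\mathsf L$ if it contains a vertex of $I$ or an end of an edge marked $\mathsf L$, and similarly for $\mathsf R$ and $O$. Put
$$\sigma=\sum_{\text{classes}}(2-\text{number of marks of the class}).$$

\begin{lemma}\label{l:open} Suppose that $D$ has $h$ vertices, that every legless vertex has an edge, and that
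\begin{enumerate}
\item[(a)] $t(F)\geq4$ for every non-empty set of edges $F$;
\item[(b)] $t(F)\geq8$ for every union of groups $F$ containing a non-singleton group.
\end{enumerate}
Then $\sigma\leq h-s$, where $s$ is the minimum size of a cut between $I$ and $O$. If there is a non-singleton group, and a strict pair $(I',O')$ with $I'\subseteq I$ and $O'\subseteq O$, then $\sigma\leq h-|O'|-1$.
\end{lemma}

\begin{proof} Whenever a singleton group marked $\mathsf L$ faces a left leg, delete that edge and give its other end a left leg, drawn along the edge and the old leg. Do likewise on the right. Whenever two legs of the same side face each other, delete one. These operations preserve $\sigma$ and the hypotheses (a) and (b). Every cut of the new diagram is a cut of the old one. We perform them for as long as possible, and from now on $I$, $O$ and $s$ refer to the resulting diagram.

Choose one left leg at each vertex of $I$ and one right leg at each vertex of $O$, and call these legs \textit{main}. Take $s$ disjoint paths from $I$ to $O$, each meeting $I$ only at its first vertex and $O$ only at its last. Every shared vertex is one of these paths. The paths use $2s$ main legs, and we call the other main legs \textit{spare}. Suppose that $\kappa$ spare legs are at vertices with a link, and $\kappa_0$ at vertices without one. We claim that
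\begin{equation}\label{e:spare}\sigma\leq h-s-\kappa/4.\end{equation}

Place $2q$ copies of $D$ in a row, alternately reflected, and join corresponding legs of adjacent copies. Contract the joins of main legs, regard the other joins as chords (they are now loops), and delete the legs at the two ends of the row. Merge each group marked $\mathsf L$ with its mirror image across the left side of its copy, and likewise for $\mathsf R$. Below, $O(1)$ denotes a quantity bounded independently of $q$. The resulting plane graph has
$$2qh-q(2s+\kappa+\kappa_0)+O(1)$$
vertices and at least $q\sigma$ classes. The number $b$ of Lemma \ref{l:closed} is $q\kappa_0+O(1)$.

Let $F$ be a non-empty union of groups of this graph avoiding the two end copies. Let $\lambda(F)$ count the flags of $F$ which, within their own copy, face a spare leg. We show that
\begin{equation}\label{e:flags}t(F)+\lambda(F)/2\geq8.\end{equation}
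A flag which is exposed within its copy stays exposed, unless it faces a main leg and its mirror image across that leg belongs to $F$. In that case we call it \textit{lost}. If $F$ lies in one copy, then its groups are unmarked and no flag is lost, so (b) gives (\ref{e:flags}).

Otherwise, it suffices to show that the first and the last copy met by $F$ each contribute at least four. Let $F'$ be the part of $F$ in one of these copies. By symmetry, assume that the other copies met by $F$ lie beyond its right side, so that flags are lost only at right legs. If $F'$ consists of singleton groups, these are all marked $\mathsf R$. None of them faces a right leg, so nothing is lost and (a) applies.

If $F'$ contains a non-singleton group, it has at least eight exposed flags. We check that at most half of those on each chosen path are lost. Losses occur only at the last vertex $z$, and there are at most two. One loss is matched by parity. If there are two, and $z$ has a half-edge outside $F'$ besides its main right leg, then $z$ has four exposed flags. In the remaining case, follow the path back from $z$ to the first vertex having a half-edge outside $F'$. Such a vertex exists, since the path starts at a left leg, and it has two exposed flags which are not lost. All other lost flags face spare legs and are counted with weight $1/2$. The contribution is therefore at least $8/2$, proving (\ref{e:flags}).

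Only $O(1)$ of the disjoint sets $F_i$ in Lemma \ref{l:closed} meet an end copy. By (\ref{e:flags}), the others contribute at most $\sum_i\lambda(F_i)/8\leq q\kappa/2$. Hence
$$2q\sigma\leq2qh-2qs-q\kappa/2+O(1),$$
and (\ref{e:spare}) follows on letting $q\rightarrow\infty$.

For the last assertion, as $\sigma$ is an integer, it remains to exclude the case $s=|O'|$, $\kappa=0$. Let $S$ be the set of first vertices of the chosen paths. In this case the vertices of $I\setminus S$ have no links and are not in $O$. So $S$ is a cut, and $S=O'$ by strictness. Every deleted edge has both ends in $I$ or both ends in $O$. It follows that a path of the original diagram which starts in $I'$ and avoids $O'$ stays in $I\setminus S$. By strictness, every vertex outside $O'$ lies in $I\setminus S$, so every edge has been deleted. This is impossible if there is a non-singleton group.
\end{proof}

\section{The Tracial Rank of a Random Graph}

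\begin{theorem}\label{t:rank} Let $\eta>0$ and $k=n^{1/2+\eta}$. With high probability, $G(n,p)$ has a packing with $\tau(P_v)=1/k$ for every $v$.
\end{theorem}

We first define the trace, then factorise its moment matrix and estimate the factors. Fix $\eps=\eta/100$ and $K=\lceil1/\eps\rceil$. The word ``bounded'' and the letter $C$ refer to constants depending only on $p$ and $\eta$.

A \textit{labelling} of a diagram $D$ is any map $\vphi:V\rightarrow[n]$. Its weight is
$$w(D,\vphi)=\prod_{\text{edges }xy}H(\vphi(x),\vphi(y))\prod_{\text{chords }xy}(-\delta_{\vphi(x),\vphi(y)}).$$

\begin{definition} A non-empty connected set $W$ of legless vertices is \textit{thin} if $|N(W)|\leq3$ and no non-empty subset of $W$ has fewer neighbours than $W$. It is \textit{faulty} if $|N(W)|\leq2$, or $|W|>K$, or $\vphi$ is not injective on $W\cup N(W)$. Let $f_W$ be the indicator of this event, and put
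\begin{equation}\label{e:a}a(D,\vphi)=\prod_{W\text{ thin}}(1-f_W).\end{equation}
\end{definition}

Every non-empty legless set with at most two neighbours contains a faulty thin set. On the free unital $*$-algebra with self-adjoint generators $e_1,\dots,e_n$ we will define
\begin{equation}\label{e:tau}\tau(e_{u_1}\cdots e_{u_l})=\sum_{h\geq0}k^{-h}\sum_{D,\vphi}a(D,\vphi)w(D,\vphi).\end{equation}
The inner sum is over labelled diagrams with $h$ vertices, no left legs, and $l$ right legs, ending at vertices labelled $u_1,\dots,u_l$. We often suppress $\vphi$ from the notation.

\begin{example} With at most two legs, $a$ vanishes unless every vertex has a leg. Thus $\tau(1)=1$, $\tau(e_u)=1/k$ and
$$\tau(e_ue_v)=\frac{\delta_{u,v}}k+\frac{1+H(u,v)-\delta_{u,v}}{k^2}.$$
The three terms in the last numerator come from two vertices joined by nothing, an edge, or a chord. Their sum vanishes if $u=v$ or $u\sim v$, and equals $1/(1-p)$ otherwise.
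\end{example}

A \textit{left diagram} is one in which the right legs end at distinct vertices, no link has both ends in $O$, and $V\setminus O$ is tight with $\partial(V\setminus O)=O$. It has at least as many left legs as right legs. Diagrams with matching labels are multiplied by placing them side by side and contracting the joined legs. The weight $w$ is multiplicative under this product.

\begin{proposition}\label{p:factor} There is a unique function $c$ on labelled plain diagrams such that every labelled diagram satisfies
\begin{equation}\label{e:factor}a(D)=\sum_{D=D_1D_2D_3^*}a(D_1)c(D_2)a(D_3),\end{equation}
where $D_1$ and $D_3$ run over left diagrams and $D_2$ over plain ones. Moreover,
\begin{enumerate}
\item $c(D^*)=c(D)$;
\item $c$ is unchanged on adding a link along the side between two consecutive left legs;
\item $c(D)=c(D')c(D'')$, where $D'$ and $D''$ are the parts of $D$ above and below a shared vertex, which is included in both;
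\item if $I\subseteq O$, then $c(D)=1$ when every vertex is shared, and $c(D)=0$ otherwise.
\end{enumerate}
\end{proposition}

\begin{proof} We expand the product (\ref{e:a}) by exploring $D$ outwards from its minimum cuts. This procedure will also be used in the next proof.

\textit{The exploration.} Fix a total order on $V$, and order subsets lexicographically. Let $A_0=(V\setminus O)^\circ$, and define $B_0\subseteq V\setminus I$ symmetrically, using $\partial^*$. Both $\partial A_0$ and $\partial^*B_0$ are minimum cuts. The complement of $B_0\cup\partial^*B_0$ minimises $|\partial(\cdot)|$ among subsets of $V\setminus O$, so it contains $A_0$. Starting from $A=A_0$, and writing $X=V\setminus(A\cup\partial A)$, repeat the following.
\begin{itemize}
\item If some vertex of $A$ has a chord to $X$, take the first such vertex $x$ and replace $A$ by $(A\setminus\{x\})^\circ$. This is a \textit{chord step}.
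\item Otherwise, take the first thin set $W$ which meets $\partial A$ and has not yet been treated, and expand its factor $1-f_W$. In the term $1$, leave $A$ unchanged. In the term $-f_W$, replace $A$ by $(A\setminus(W\cup N(W)))^\circ$. In the latter case we say that $W$ is \textit{forced}.
\end{itemize}
When neither rule applies, carry out the symmetric procedure on $B$, starting from $B_0$. This writes $a(D)$ as a sum over \textit{histories}. The value of a history is the product of the factors $-f_W$ of its forced sets and the factors $1-f_W$ of its untreated sets.

Suppose a thin set $W$ meets $\partial A$ in $U\neq\emptyset$. Since $U$ is legless, $Y=A\setminus(W\cup N(W))$ is a proper subset of $A$, and
\begin{equation}\label{e:dY}\partial Y\subseteq(\partial A\setminus U)\cup(N(W)\cap A).\end{equation}
By tightness, $|N(W)\cap A|>|U|$. The set $W\cap X$ has its neighbours in $U\cup(N(W)\setminus A)$, so it has fewer of them than $W$, and must be empty. Thus
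\begin{equation}\label{e:W}W\subseteq A\cup U, \ \ \ |U|<|N(W)\cap A|\leq3.\end{equation}
In particular, no thin set meets both $\partial A$ and $\partial^*B$, and forced sets are pairwise disjoint. A history is determined by its forced sets, so there are at most $2^{|V|+|E|}$ histories, where $E$ is the set of edges.

\textit{Layers.} A step from $A$ to $A'$ defines a \textit{left layer} $\Gamma(A',A)$, with cuts $\partial A'$ and $\partial A$. Right layers are defined symmetrically. The \textit{central layer} is the subgraph on $V\setminus(A_0\cup B_0)$, with cuts $\partial A_0$ and $\partial^*B_0$. The \textit{interior} of a layer consists of its vertices in neither cut. Thin sets in the interior of a layer are never treated. Hence a history has value zero if some interior contains a non-empty set with at most two neighbours. We discard all such histories.

We now show that the layers can be cut out along curves. Contract the left and right sides of the square to points $\lambda$ and $\rho$. By Lemma \ref{l:tight}(2), $A\cup\{\lambda\}$ is connected, and it is adjacent to every vertex of $\partial A$. We claim that the same holds for $X\cup\{\rho\}$ when chords may also be used.

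First, each vertex of $\partial A$ is adjacent to the component of $\rho$. Initially this is Lemma \ref{l:tight}(1). After a step with new set $Y^\circ$, each vertex of $\partial Y$ is adjacent to the old set $X\cup\{\rho\}$ or to the forced set. The forced set is connected, meets the old cut, and lies in the new set $X$. So Lemma \ref{l:tight}(1) applies again. Second, any other component lies in the interior of the new layer (initially, of the central layer). It therefore has three neighbours in $\partial A$, which gives a $K_{3,3}$ minor. This proves the claim.

Consequently there is a curve from the top of the square to the bottom, unique up to isotopy, with the following properties. It passes through the vertices of $\partial A$. It has $A$ on its left, and has $X$ and the links within $\partial A$ on its right. It crosses only the chords between $A$ and $X$, once each. The same holds for $B$, and each layer lies between two consecutive curves.

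\textit{The factorisation.} No chords cross the two final curves. So each history determines a factorisation $D=D_1D_2D_3^*$ as in (\ref{e:factor}), and the untreated sets inside the final $A$ and $B$ contribute $a(D_1)a(D_3)$.

Conversely, fix such a factorisation. Let $A_\infty$ and $B_\infty$ be the sets of vertices of $D_1$ and $D_3^*$ outside $D_2$. By Lemma \ref{l:tight}, $A_\infty\subseteq Y^\circ$ whenever $A_\infty\subseteq Y$, and similarly for $B_\infty$. In particular, $A_0$ contains $A_\infty$ and avoids $B_\infty\cup O(D_2)$. For $Z\subseteq V(D_2)\setminus O(D_2)$, the set $\partial(A_\infty\cup Z)$ equals $\partial Z$ computed in $D_2$. Hence the histories of $D$ ending at $(A_\infty,B_\infty)$ correspond to the histories of $D_2$ ending at $(\emptyset,\emptyset)$. The additional thin sets meeting the final cuts are all assigned the term $1$.

Define $c(D_2)$ to be the total value of the histories of $D_2$ ending at $(\emptyset,\emptyset)$, averaged over all orders of its vertices. Averaging over the orders of $V$ gives (\ref{e:factor}).

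For plain $D$, the right side of (\ref{e:factor}) is $c(D)$ plus terms in which $D_2$ has fewer vertices. This gives uniqueness, and hence (1). It also gives (2) and (3) by induction on $|V|$. For (2), the new link does not affect $a$, and the factorisations of the two diagrams correspond: the link goes into $D_2$ if both its ends lie in $O(D_1)$, and into $D_1$ otherwise. For (3), $a(D)=a(D')a(D'')$, and factorisations of $D$ are pairs of factorisations of $D'$ and $D''$.

Finally, if $I\subseteq O$, then $A_0=\emptyset$ and both initial cuts equal $I$. A connected set of non-shared vertices is adjacent to at most two shared ones, so the central layer has empty interior in any history we keep. No step is then possible, and (4) follows.
\end{proof}

Call a chord \textit{short} if it bounds a triangular face together with two edges. Given a set $\mc D$ of diagrams with $l$ left and $r$ right legs, and $g\in\{a,c\}$, define an $n^l\times n^r$ matrix by
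$$S_g(\mc D)(\bu,\bv)=\sum_{D\in\mc D}\sum_\vphi g(D,\vphi)w(D,\vphi).$$
Here $\vphi$ runs over the labellings which read $\bu$ on the left legs and $\bv$ on the right legs.

\begin{proposition}\label{p:norm} With high probability, the following holds for all $h,l,r$ and every set $\mc D$ of diagrams with $h$ vertices, $l$ left legs and $r$ right legs which is closed under adding and removing short chords:
\begin{enumerate}
\item $\|S_a(\mc D)\|\leq C^{h+l+r}n^{21\eps h}(\sqrt n)^{h}$;
\item $\|S_c(\mc D)\|\leq C^{h}n^{21\eps h}(\sqrt n)^{h-(l+r)/2}$, if the diagrams are plain.
\end{enumerate}
\end{proposition}

\begin{proof} By Theorem \ref{t:gm}, with high probability $\|M_\Gamma\|\leq n^{\nu(\Gamma)/2+\eps}$ for all $\Gamma$ up to any prescribed bounded size. This is the only use of randomness. We prove (2) and indicate the changes for (1) at the end.

It suffices to consider the diagrams which give a fixed $D^0$ when their short chords are removed, and to fix the order on $V$. Expand $c$ as a sum over histories. There are at most $C^h$ pairs consisting of a diagram and a history.

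\textit{Step 1: pieces of bounded size.} In $D^0$, subdivide each edge and join the midpoints of any two edges forming a corner. This gives a planar graph with $O(h)$ vertices. By the separator theorem \cite{lt}, removing an arbitrarily small fixed fraction of its vertices leaves components of bounded size. Replace each removed midpoint by the ends of its edge, and also remove the vertices of large degree in $D^0$. We obtain a set of at most $\eps h$ vertices, called \textit{roots}, with the following property. In $D^0$ together with all possible short chords, the non-roots have bounded degree and form components of bounded size. We call these components \textit{clusters}.

From each non-central layer, delete the vertices which lie in both of its cuts and have no edge in the layer. A vertex belongs to a layer without lying in both cuts for at most two left and two right layers. In each of them it is adjacent to at most two vertices lying in both cuts. So the layers now have at most $13h$ vertices in total.

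Call a layer \textit{small} if it has at most $K$ vertices, and \textit{large} otherwise. A small layer forms a single \textit{piece}. A large layer has one piece for each cluster that it meets. This piece consists of the vertices of the cluster in the layer, together with the roots of the layer joined to them by a link or a possible short chord. Edges between two roots of a large layer are assigned to no piece. There are at most $13h$ pieces, each of bounded size.

\textit{Step 2: equality patterns.} Split the sum according to the labels of the roots, the pattern of equal labels on each piece, and the pattern on $W\cup N(W)$ for each thin $W$ with $|W|\leq K$. Each vertex lies in a bounded number of such sets $W$, since their vertices have at most $K+2$ neighbours. So there are at most $C^hn^{\eps h}$ terms. In each term the value of the history is constant. We discard the terms in which every labelling contributes zero.

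Group together the edges of a piece which have the same unordered pair of labels, and orient them so that corresponding ends have equal labels. Edges in no piece form singleton groups.

\textit{Step 3: cancellation.} Call a group a \textit{fold} if it consists of exactly two edges $xy$, $yz$ which form a corner of $D$. In a term with a fold, take the first one. As $\vphi(x)=\vphi(z)$ and $H$ has zero diagonal, $xz$ is not an edge. If the face at this corner is a triangle, remove its chord $xz$. Otherwise, add the short chord $xz$ in this face.

The history is unaffected, because $x$ and $z$ lie in a common layer, so that this chord never triggers a chord step. The pieces and groups are also unaffected. So is the set of folds, since the ends of the chord lie next to the edges $xy$ and $yz$, which belong to no other group. The operation is thus an involution which changes the sign of the term. We may therefore keep only the terms without folds.

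View a layer as a diagram between its two curves. Its legs are those at its cuts, together with the chords leaving it across a curve. A chord to a vertex deleted in Step 1 is continued, as a leg, towards the central layer. We claim that this diagram satisfies the hypotheses of Lemma \ref{l:open}.

Every non-empty legless set has at least three neighbours. In particular, the layer is simple and its legless vertices have edges. Given a non-empty set of edges $F$, let $Y$ be the set of vertices with an exposed flag, and $Z$ the set of other ends of edges of $F$. Then $Z$ is legless, $N(Z)\subseteq Y$ and $t(F)\geq2|Y|$. This gives (a).

Suppose (b) fails for $F$, so that $|Y|\leq3$. Every component of $Z$ is then thin, with exactly the three vertices of $Y$ as neighbours. Two components would enclose a vertex of $Y$, and together with everything they enclose would form a legless set with two neighbours. If there is one component, it is untreated and hence not faulty, so $\vphi$ is injective on $Z\cup Y$. This is impossible, as $F$ contains a non-singleton group. Thus $Z=\emptyset$, and $F$ consists of two edges $xy$, $yz$ with $\vphi(x)=\vphi(z)$. Only two flags at $y$ are exposed, so $F$ is a fold, a contradiction.

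\textit{Step 4: the exponent of a layer.} Off the diagonal, $H(u,v)^j=\alpha_j+\beta_jH(u,v)$, where $\alpha_1=0$ and $|\alpha_j|,|\beta_j|\leq C^j$. Expand the factor of each group in this way, and call the group \textit{live} if the term $H$ is chosen. Write each prescribed inequality between labels of vertices not in a common piece as $1-\delta$, and expand again. This multiplies the number of terms by at most $C^h$.

Each piece now defines a simple graph, obtained by identifying vertices with equal labels and keeping one edge for each live group. Regard labels constrained to be equal as a single variable, freeze the labels of the roots, and order the layers from left to right. Let $\nu_i$ be the sum of $\nu$ over the pieces of the $i$-th layer, with inputs and outputs as in section \ref{s:gm}. By (\ref{e:circuit}), each term has norm at most
\begin{equation}\label{e:term}C^hn^{13\eps h}(\sqrt n)^{\sum_i\nu_i}.\end{equation}
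Note that a vertex with a left leg in its layer is an input, a vertex with a right leg is an output, and a root is both.

Choose a minimum cut in the graph of each piece, and give its vertices both marks. Mark with $\mathsf L$ the vertices joined to an input by a path avoiding the cut. Leave unmarked the isolated vertices which are neither inputs nor outputs, and mark the rest with $\mathsf R$. Then $\nu$ is the sum over the vertices of two minus the number of marks. Give each live group a mark common to its ends, and mark the edges in no piece arbitrarily.

A vertex of a piece graph outside the cut contains no root. It is therefore a union of classes of the layer, and its marks include theirs. Hence $\nu_i\leq\sigma$, and Lemma \ref{l:open} applies. Let $h_i$ be the number of vertices of the layer before the deletions of Step 1. Deleted vertices contribute equally to $h_i$ and to every cut. We obtain
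\begin{equation}\label{e:basic}h_i-\nu_i\geq|\partial A|\end{equation}
for a left layer $\Gamma(A',A)$, by Lemma \ref{l:tight}(2), and also for the central layer with $A=A_0$.

For a small left layer, (\ref{e:basic}) improves by one under the following condition.
\begin{enumerate}
\item[($\dagger$)] Some $x\in A\setminus A'$ is constrained to have the same label as another vertex outside $A'$.
\end{enumerate}
If the layer has a non-singleton group, this is the last assertion of Lemma \ref{l:open}. Otherwise all its edges are live. The minimum cut of its piece then pulls back to a cut $S$ of the layer, and $h_i-\nu_i$ is at least $|S|$ plus the number of identifications outside $S$. (Here we include the deleted vertices in $S$.) Equality in (\ref{e:basic}) forces $S=\partial A$, by strictness, so $x$ is identified with no other vertex of the layer. Then ($\dagger$) makes $x$ an output. But $x$ is joined to an input by a path avoiding $S$, a contradiction.

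\textit{Step 5: adding the exponents.} Let $m_i$ and $m_i'$ be the sizes of the two cuts of the $i$-th layer, with $m_i=|\partial A|$ for a left layer. Put $d_i=h_i-\nu_i$ for small layers and $d_i=h_i-\nu_i+1$ for large ones. Call $2d_i-m_i-m_i'$ the \textit{profit} of the layer. We have
$$\sum_i\Big(h_i-\frac{m_i+m_i'}2\Big)=h-\frac{l+r}2,$$
and there are at most $13\eps h$ large layers. If the total profit is non-negative, it follows that $\sum_i\nu_i\leq h-(l+r)/2+13\eps h$. Then (2) follows from (\ref{e:term}) and the count of terms.

The central layer has non-negative profit, so by symmetry it suffices to treat the left layers. Call a vertex of $\partial A$ an \textit{orphan} if it has no right leg in $D$ and no edge to $X$. We show that the profit accumulated on the left is always at least the number of orphans. By Lemma \ref{l:tight}(1), there are no orphans initially, and after a step with new set $Y^\circ$ all orphans lie in $\partial Y$. Since $X$ only grows, a vertex of the old cut cannot become an orphan.

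In a chord step, $m_i'\leq m_i+1$ and ($\dagger$) holds, so the profit is at least one. The only possible new orphan is $x$.

When $W$ is forced, (\ref{e:dY}) shows that there are no new orphans, since the vertices of $N(W)$ have edges to $W$. Let $U=W\cap\partial A$. By (\ref{e:W}) there are two cases.

In the first, $|N(W)\cap A|=|U|+1$ and $N(W)\cap X=\emptyset$. Then $m_i'\leq m_i+1$, so the profit is at least $-1$. The vertices of $U$ were orphans, and they leave the cut.

In the second, $U=\{z\}$, and $N(W)$ consists either of three vertices of $A$, or of two vertices of $A$ and a neighbour $y\in X$ of $z$. Then $m_i'\leq m_i+2$. If $|W|>K$, the layer is large. Otherwise, as $W$ is faulty, two vertices of $W\cup N(W)$ have equal labels. They cannot be the adjacent vertices $y$ and $z$, so one of them lies in $A$, and ($\dagger$) holds. Either way $d_i\geq m_i+1$, and the profit is non-negative. This proves (2).

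For (1), treat the whole diagram as a single layer in which no thin set is treated. Only simple diagrams contribute, and these have $O(h)$ links. Steps 1--4 apply unchanged, and Lemma \ref{l:open} bounds the exponent by $h$.
\end{proof}

It remains to assemble these facts. The positivity argument at the end is similar to the one for deformed Fock spaces in \cite{bs}.

\begin{proof}[Proof of Theorem \ref{t:rank}] Assume the conclusions of Proposition \ref{p:norm}, with $n$ large. By part (1), the series (\ref{e:tau}) converges absolutely as a series in $h$. Neither $a$ nor $w$ depends on the side at which a leg ends. So $\tau$ is invariant under rotation and reversal of words.

Consider two consecutive legs, with labels $u$ and $v$. If they end at the same vertex and $a\neq0$, then $u=v$ and nothing lies between them, so they may be merged. The other diagrams fall into triples, with no link, an edge, or a chord along the side between these legs. Each triple contributes a multiple of $1+H(u,v)-\delta_{u,v}$. Hence $\tau$ vanishes on the ideal generated by the elements $e_u^2-e_u$ and $e_ue_v$, $u\sim v$. If $\tau$ is positive, its GNS representation therefore gives the required packing.

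Define matrices $M$, $L$ and $Q$, indexed by words over $[n]$, whose $(l,r)$ blocks are
$$\sum_hk^{-h+(l+r)/2}S_g(\mc D_{h,l,r}).$$
Here $\mc D_{h,l,r}$ consists of diagrams with $h$ vertices, $l$ left legs and $r$ right legs. For $M$ we take all diagrams and $g=a$. For $L$ we take left diagrams and $g=a$. For $Q$ we take plain diagrams and $g=c$. Then
$$M(\bu,\bv)=k^{(l+r)/2}\tau(e_{u_l}\cdots e_{u_1}e_{v_1}\cdots e_{v_r}),$$
so we must show that $M\geq0$.

Call a word a \textit{walk} if its consecutive letters are distinct and non-adjacent in $G$. By Proposition \ref{p:factor}(1) and (2), $Q$ is symmetric, and each term of its series vanishes unless both indices are walks. We thus need only the columns of $L$ indexed by walks. Closing the set of left diagrams under addition of short chords does not change these columns, because each new diagram has a chord between consecutive vertices of $O$. So all the series involved converge absolutely, by Proposition \ref{p:norm}. Each row of $L$ is finitely supported, and (\ref{e:factor}) gives
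$$M=LQL^*.$$
It remains to show that $Q\geq0$.

Cut a plain diagram at its shared vertices into \textit{sections}. By Proposition \ref{p:factor}(3), the contribution of a labelled diagram to $Q$ is the product of those of its sections. Let $x,y\in[n]\cup\{\emptyset\}$ be the labels of the shared vertices at the top and bottom of a section, with $\emptyset$ indicating that there is none. The sections with no other vertices contribute $1+H(x,y)-\delta_{x,y}$ in total, or $1$ if $x$ or $y$ is $\emptyset$. Denote this number by $\omega(x,y)$.

By Proposition \ref{p:factor}(1) and (4), any other contributing section has $j\geq1$ left legs and $j'\geq1$ right legs at non-shared vertices. Let $b^{x,y}_{j,j'}$ be the $n^j\times n^{j'}$ matrix given by the sum of these sections. If such a section has $h$ vertices, at least half of them are not shared, so that $h-(l+r)/2\geq h/4$. As $\sqrt n/k=n^{-100\eps}$, Proposition \ref{p:norm}(2) gives
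\begin{equation}\label{e:small}\sum_{j,j'\geq1}2^{j+j'}\max_{x,y}\|b^{x,y}_{j,j'}\|\leq\sum_{h\geq2}h^2(2C)^hn^{-4\eps h}\leq\frac12.\end{equation}

Put $Q^\emptyset=Q$. For $x\in[n]$, let $Q^x(\bu,\bv)$ be the contribution to $Q(x\bu,x\bv)$ of the diagrams whose first left and first right legs end at the same vertex. Define $\Delta$ by $\Delta(\emptyset,\emptyset)=1$ and $\Delta(x\bu,x\bv)=Q^x(\bu,\bv)$, its other entries being zero. Let $\Delta_j=1^{\ten j}\ten\Delta$ act on words of length at least $j$, with the identity on the first $j$ letters. All these matrices are real and symmetric. Separating the first section below $x$, we obtain
\begin{equation}\label{e:rec}Q^x(\bu,\bv)=\omega(x,u_1)\Delta(\bu,\bv)+\sum_{j,j'\geq1}b^{x,y}_{j,j'}(\bu',\bv')\Delta(\bu'',\bv'').\end{equation}
Here $\bu=\bu'\bu''$ and $\bv=\bv'\bv''$, with $\bu'$ and $\bv'$ of lengths $j$ and $j'$, and $y$ is the first letter of $\bu''$. The first letter of the empty word is taken to be $\emptyset$.

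We prove by induction on $m$ that
\begin{equation}\label{e:ind}\la Q^xf,f\ra\geq\tfrac12\la\Delta f,f\ra\geq0\end{equation}
for every $x$ and every real $f$ supported on words $\bu$ of length at most $m$ such that $x\bu$ is a walk. The case $m=0$ is trivial. Given the claim for $m-1$, the definition of $\Delta$ shows that $0\leq\Delta_1\leq2\Delta$ as forms on walks of length at most $m$. Iterating, $0\leq\Delta_j\leq2^j\Delta$ there. The matrix $\Delta$ is block diagonal in the first letter. So by the Cauchy--Schwarz inequality, the $(j,j')$ term of (\ref{e:rec}) contributes at most
$$\max_y\|b^{x,y}_{j,j'}\|\,\la\Delta_jf,f\ra^{1/2}\la\Delta_{j'}f,f\ra^{1/2}\leq2^{j+j'}\max_y\|b^{x,y}_{j,j'}\|\,\la\Delta f,f\ra$$
in absolute value. The first term of (\ref{e:rec}) contributes at least $\la\Delta f,f\ra$, since $\omega(x,u_1)\geq1$ on the support of $f$. Now (\ref{e:small}) gives (\ref{e:ind}). Taking $x=\emptyset$, we conclude that $Q\geq0$.
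\end{proof}

\section{Applications to the Colouring Game}

\begin{theorem}\label{t:main} For every $p\in(0,1)$ there is $c_p>0$ such that, for every $\eta>0$, the graph $G=G(n,p)$ satisfies
$$c_p\sqrt n\leq\xi_{tr}(G)\leq n^{1/2+\eta}, \ \ \ \ c_p\sqrt n\leq\chi_{qc}(G)\leq n^{1/2+\eta}$$
with high probability.
\end{theorem}

Independent copies of a packing colour each vertex up to a projection of very small trace, as in the rejection sampling used for remote state preparation \cite{bhlsw}. A perfect strategy must also colour this remainder. We do so with a Fourier transform, similar to the one which turns flat orthogonal representations into quantum colourings in \cite{cmnsw}.

\begin{proposition}\label{p:exact} Let $G$ be a graph on $[n]$, $n\geq2$, having a packing with $\tau(P_v)\geq1/k$ for all $v$. Put $d=\lceil\log_2n\rceil$, $\mu=\lceil\|H\|\rceil$ and $t=1+\mu d$. Then
$$\chi_{qc}(G)\leq\lceil k\ln(n^2dt)\rceil+2d+t.$$
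\end{proposition}

\begin{proof} Let $m=\lceil k\ln(n^2dt)\rceil$. Embed the $m$-th tensor power of the given algebra, preserving the trace, in a II$_1$ factor $\mc M$. Put
$$Q_{v,i}=(1-P_v)^{\ten(i-1)}\ten P_v\ten1^{\ten(m-i)}, \ \ \ R_v=(1-P_v)^{\ten m}, \ \ \ R=\bigvee_vR_v.$$
For each $i$, the $Q_{v,i}$ form a packing. Also $\sum_iQ_{v,i}=1-R_v$, and $\tau(R)\leq ne^{-m/k}\leq(ndt)^{-1}$.

Assign distinct strings of $d$ bits to the vertices. Let $H_l$ retain the entries of $H$ at the pairs which first differ in the $l$-th bit, and be zero elsewhere. Then $H=\sum_lH_l$. Each $H_l$ is a direct sum of off-diagonal parts of $2\times2$ block decompositions of principal submatrices of $H$, so $\|H_l\|\leq\mu$. Hence there are unit vectors $\xi_{v,l}$ in the $l$-th summand of $\mc H=\bigoplus_{l=1}^d\mathbb C^n$ with Gram matrix $1+H_l/\mu$. Put
$$\pi_v=\sum_l|\xi_{v,l}\ra\la\xi_{v,l}|, \ \ \ S_v=(1-\pi_v)\ten R_v\in\mc B(\mc H)\ten\mc M.$$

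Let $\{|b\ra\}$ be an orthonormal basis of $\mc H$. By the bound on $\tau(R)$, there are partial isometries $w_{j,b}\in\mc M$, $1\leq j<t$, with initial projection $R$, whose ranges are orthogonal to each other and to $R$. Let $j\mapsto l(j)$ take each value in $[d]$ exactly $\mu$ times, and define
$$g_{v,0}=S_v, \ \ \ g_{v,j}=\Big(\sum_b|\xi_{v,l(j)}\ra\la b|\ten w_{j,b}\Big)S_v, \ \ \ 1\leq j<t.$$
Then $g_{u,i}^*g_{v,j}=0$ for $i\neq j$, and
$$g_{u,j}^*g_{v,j}=\big(\delta_{u,v}+H_{l(j)}(u,v)/\mu\big)S_uS_v, \ \ \ j\geq1.$$
With $\zeta$ a primitive $t$-th root of unity, put $f_{v,s}=t^{-1/2}\sum_{j=0}^{t-1}\zeta^{js}g_{v,j}$ for $s\in\mathbb Z_t$. We have
$$f_{v,s}^*f_{v,s'}=\delta_{s,s'}S_v, \ \ \ \sum_sf_{v,s}f_{v,s}^*=\sum_jg_{v,j}g_{v,j}^*,$$
while for $u\sim v$,
$$f_{u,s}^*f_{v,s}=t^{-1}(1+H(u,v))S_uS_v=0.$$

Assign to the vertex $v$ the following projections:
\begin{itemize}
\item $(1-\pi_v)\ten Q_{v,i}$, for the colour $i\in[m]$;
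\item $f_{v,s}f_{v,s}^*$, for the colour $s\in\mathbb Z_t$;
\item $|\xi_{v,l}\ra\la\xi_{v,l}|\ten1-\sum_{l(j)=l}g_{v,j}g_{v,j}^*$, for the colour $(l,\beta)\in[d]\times\{0,1\}$, if the $l$-th bit of $v$ is $\beta$, and zero otherwise.
\end{itemize}
They sum to $1$, and so form a PVM. We have checked orthogonality along edges for the first two kinds of colour. For the third, $\xi_{u,l}\perp\xi_{v,l}$ whenever $u\neq v$ have the same $l$-th bit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}] With high probability $\|H\|=O(\sqrt n)$, so Lemma \ref{l:lower} gives the lower bounds. Theorem \ref{t:rank}, applied with $\eta/2$, gives a packing with $k=n^{1/2+\eta/2}$. Proposition \ref{p:exact} then gives $\chi_{qc}(G)=O(k\log n)$.
\end{proof}

\begin{remark} The Navascu\'es--Pironio--Ac\'in hierarchy \cite{npa} yields lower bounds which increase to $\chi_{qc}$ \cite[\S3]{psstw}. By Theorem \ref{t:main}, with high probability no level of it, even one depending on $n$, certifies that $G(n,p)$ needs more than $n^{1/2+\eta}$ colours. By contrast, the commutative hierarchy considered in \cite{bhkkmp,km} is eventually exact.
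\end{remark}

\begin{remark} If the conjecture of \cite{cmnsw} holds, or merely if $\chi_q(G(n,1/2))\geq n^{1/2+\delta}$ with high probability for some $\delta>0$, then almost every graph separates $\chi_q$ from $\chi_{qc}$. In particular, no argument valid in all tracial von Neumann algebras can prove such a lower bound.
\end{remark}

\section{Outlook}

We have shown that the commuting quantum chromatic number and the tracial rank of a dense random graph grow with exponent $1/2$. The following questions are not addressed by our proof.
\begin{enumerate}
\item Can the factor $n^{o(1)}$ be replaced by a constant?
\item Can the trace (\ref{e:tau}) be approximated by matrices, and what is the order of $\chi_q(G(n,p))$?
\item Is $\chi_{qc}(G(n,p))=(np)^{1/2+o(1)}$ when $p$ decays polynomially?
\item Does the same exponent hold for explicit pseudorandom graphs, such as Paley graphs? For each $\eta$, our proof uses only finitely many graph matrix bounds.
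\end{enumerate}

\end{document}
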